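# Finitely presented branch groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct finitely presented branch groups. Our examples are self-similar and just-infinite, have the congruence subgroup property, and satisfy $G=G\wr \mathrm{GL}_n(\mathbb F_2)$. Every finitely presented self-similar group embeds in one of them. So does every finitely generated group of bounded automata, including the Grigorchuk group. The same method gives a non-trivial finitely presented group isomorphic to its direct square.

## 1. Introduction

A group $G$ of automorphisms of a rooted tree is a *branch group* if it is transitive on each level and each rigid level stabilizer $\operatorname{Rist}_G(d)$ has finite index. Just-infinite groups fall into three types: simple, hereditarily just-infinite, and branch [G2]. Finitely presented examples of the first two types are classical. Whether any branch group is finitely presented is a long-standing question; see [BGS].

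### Previous results

The known results pointed to a negative answer. The Grigorchuk group is not finitely presented, although it has a presentation obtained by iterating a substitution [Ly]. Bartholdi [Ba] extended both statements to finitely generated, contracting, self-similar regular branch groups. He expected the failure of finite presentability to persist without the contraction hypothesis.

Finitely *generated* branch groups with $G=G\wr A$ go back to P. M. Neumann [Ne]. Bartholdi, Siegenthaler and Zalesskii [BSZ] developed the congruence subgroup problem for branch groups, with later advances in [Ga, GS]. Their computation for the Hanoi towers group rests on a presentation with new relations at every level of the tree.

### New results

We call a group *self-similar* if it acts faithfully on a regular rooted tree of finite degree and is closed under taking sections. No transitivity is required.

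**Theorem A.** *Let $H$ be a finitely presented self-similar group. There are an integer $n$ and a finitely presented group $G\le\operatorname{Aut}(X^*)$, where $X=\mathbb F_2^n\smallsetminus\{0\}$, such that $H$ embeds in $G$ and*
$$G=G\wr_X \mathrm{GL}_n(\mathbb F_2)$$
*under the identification $\operatorname{Aut}(X^*)=\operatorname{Aut}(X^*)\wr\operatorname{Sym}(X)$.*

*The group $G$ is a self-similar regular branch group, and every non-trivial normal subgroup of $G$ contains a level stabilizer. Thus $G$ is just-infinite, and its congruence, branch and rigid kernels are trivial. For $H=1$, the group $G$ can be chosen to be generated by a finite automaton.*

**Theorem B.** *Every finitely generated group of bounded finite-state automorphisms of a regular rooted tree embeds in a finitely presented just-infinite branch group.*

In particular, the Grigorchuk, Gupta–Sidki, Basilica and three-peg Hanoi towers groups embed in finitely presented residually finite groups. By contrast, Grigorchuk's finitely presented overgroup of his group [G1] is not residually finite [SW]. The embedding statement in Theorem A is a residually finite counterpart of Zaremsky's theorem [Za] that finitely presented self-similar groups embed in finitely presented simple groups.

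The method also solves Problem (FP2) of [BMS].

**Theorem C.** *There is a non-zero finitely presented unital ring isomorphic to its direct square. There is a non-trivial finitely presented group isomorphic to its direct square.*

Tyrer Jones [TJ] constructed a non-trivial finitely generated group isomorphic to its square. Baumslag and Miller [BM] constructed a non-trivial finitely presented group that maps onto its square.

### The idea

Start with a surjection $\psi\colon\Lambda\to\Lambda\wr A$ from a finitely presented group. To turn $\psi$ into an isomorphism, one must impose the relations in $\ker\psi$ at every level of the tree.

Suppose that for each relator $w$ there is an element $e$ that has both $w$ and $e$ itself among its sections. The single relation $e=1$ then imposes $w=1$ at every level, up to central errors. This is a form of the Eilenberg swindle. Three further ingredients are needed.

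1. The elements $e$ require new generators, whose own relations must also be imposed at every level. A commutator trick, of the kind used in [Ne], lets one finite subgroup have all the generators among its sections, including its own elements.
2. The central errors disappear when the groups involved have trivial Schur multiplier.
3. The action on the tree must be faithful. We ensure this by giving the elements $e$ extra sections in a subgroup already known to act faithfully.

Sections 3 and 4 construct $G$ from an auxiliary object called a seed. Section 5 constructs seeds, and Sections 6 and 7 prove the theorems.

## 2. Preliminaries

Groups act on the right, and $[g,h]=g^{-1}h^{-1}gh$. Normal closure is denoted by $\langle\!\langle\cdot\rangle\!\rangle$.

Let $A$ be a permutation group on a finite set $X$. Elements of $L\wr_XA=L^X\rtimes A$ are written $g=(g_x)_{x\in X}\,a$, so that $(gh)_x=g_xh_{x^g}$. We write $x*l$ for the element of $L^X$ with coordinate $l$ at $x$ and $1$ elsewhere. A homomorphism $f\colon L\to L'$ induces $f_*\colon L\wr A\to L'\wr A$.

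A *recursion* on $L$ is a homomorphism $\varphi\colon L\to L\wr\operatorname{Sym}(X)$. The *section* of $g$ at $x$ is $g@x=\varphi(g)_x$. The recursion defines an action on $X^*$ by $(xw)^g=x^gw^{g@x}$. The kernel of this action is the largest subgroup $J$ with $\varphi(J)\le J^X$.

The recursion is *faithful* if $J=1$. It is *finite-state* if every element has only finitely many iterated sections. It suffices to check the latter condition on generators.

A group is *superperfect* if its first two integral homology groups vanish. The group $\mathrm{GL}_n(\mathbb F_2)$ is superperfect for $n\ge5$ [St]. Free products of superperfect groups are superperfect, by the Mayer–Vietoris sequence. So are extensions of superperfect groups by superperfect groups, by the Lyndon–Hochschild–Serre spectral sequence. In particular, $L\wr_XA$ is superperfect whenever $L$ and $A$ are.

**Lemma 2.1.** *Let $L$ be finitely generated and perfect, and let $L/K$ be finitely presented and superperfect. Then $K$ is the normal closure of a finite set, and $K=[K,L]$.*

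*Proof.* The first assertion is standard. The second follows from the exact sequence $H_2(L/K)\to K/[K,L]\to H_1(L)$. ∎

**Lemma 2.2.** *Let $A$ be transitive on $X$, and let $P$ be normal in $L\wr_XA$. Then*
$$I(P)=\{l\in L: x*l\in P\}$$
*is a normal subgroup of $L$, independent of $x$, and $I(P)^X\le P$. If $M$ is the normal closure in $L$ of a set of coordinates of elements of $P\cap L^X$, then $[M,L]\le I(P)$.*

*Proof.* The first assertions follow by conjugating by $x*L$ and by $A$. For $g\in P\cap L^X$ and $l\in L$, we have $x*[g_x,l]=[g,x*l]\in P$. Thus each $g_x$ is central modulo $I(P)$, and hence so is $M$. ∎

**Lemma 2.3.** *Let $B$ be perfect, and let $L$ be generated by the images of homomorphisms $f_1,\dots,f_r\colon B\to L$. Let $x_1,\dots,x_r\in X=\mathbb F_2^n\smallsetminus\{0\}$ be linearly independent, and put*
$$u(b)=\prod_{i=1}^r x_i*f_i(b).$$
*Then $u(B)$ and $\mathrm{GL}_n(\mathbb F_2)$ generate $L\wr_X\mathrm{GL}_n(\mathbb F_2)$.*

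*Proof.* Fix $i$. Choose $a\in\mathrm{GL}_n(\mathbb F_2)$ fixing $x_i$ and sending $x_l$ to $x_l+x_i$ for all $l\ne i$. The sets $\{x_l\}$ and $\{x_l^a\}$ meet only in $x_i$. Hence
$$[u(b),u(c)^a]=x_i*f_i([b,c])\qquad(b,c\in B).$$
Since $B$ is perfect, the subgroup generated contains $x_i*f_i(B)$. Transitivity on $X$ finishes the proof. ∎

**Lemma 2.4.** *If $k\ge4$ is even and divides $n$, then $\mathrm{GL}_n(\mathbb F_2)$ is generated by three subgroups isomorphic to $\mathrm{GL}_k(\mathbb F_2)$.*

*Proof.* The first subgroup is the upper left corner. The second is the diagonally embedded copy, with $n/k$ equal blocks. It contains the permutation matrix $\alpha=(1\,2)(3\,4)\cdots(n-1\ n)$. The third is a conjugate of the second containing $\beta=(2\,3)(4\,5)\cdots(n\,1)$.

Write $i\sim j$ if $i=j$ or if both elementary matrices $e_{ij},e_{ji}$ lie in the subgroup generated. Since $[e_{ij},e_{jl}]=e_{il}$ for distinct $i,j,l$, this is an equivalence relation. It is preserved by $\alpha$ and $\beta$.

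The class of $2$ contains $2^\alpha=1$ and $2^\beta=3$. It is therefore invariant under the transitive group $\langle\alpha,\beta\rangle$. So the subgroup contains all elementary matrices. ∎

## 3. A finitely presented solution of $G\cong G\wr A$

Fix an even integer $k\ge6$ and put $B=\mathrm{GL}_k(\mathbb F_2)$.

**Definition.** A *seed of rank $m$* is a free product $S$ of $m$ copies of $B$, together with a recursion $\varphi\colon S\to S\wr\operatorname{Sym}(Y)$, such that the kernel $J$ of the action on $Y^*$ satisfies:

- **(S1)** $S/J$ is finitely presented.
- **(S2)** There is a subgroup $Q\cong B*B$ of $S$ with $Q\cap J=1$.
- **(S3)** The normal closure of $\varphi(J)$ in $S\wr\operatorname{Sym}(Y)$ is $J^Y$.

This section and the next prove the following.

**Theorem 3.1.** *Let $S$ be a seed of rank $m\le k-6$. For some $n$, with $X=\mathbb F_2^n\smallsetminus\{0\}$ and $A=\mathrm{GL}_n(\mathbb F_2)$, there is a finitely presented perfect group $G$ containing $S/J$, and an isomorphism $G\to G\wr_XA$ that is a faithful recursion. If the recursion induced on $S/J$ is finite-state, so is the recursion on $G$.*

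### The group $\Lambda$

Let $R$ be a free product of three copies of $B$. Let $T,U,U'$ be further copies of $B$, and let $V$ be a copy of $S*T*U'$. Put
$$E=T*U,\qquad \Lambda_0=R*S*T*U*U',\qquad \Lambda=\Lambda_0*V.$$
These groups are finitely presented and superperfect. We define three auxiliary homomorphisms.

First, let $\rho\colon\Lambda_0\to\Lambda$ be the identity on $R$, an isomorphism $U\to U'$ on $U$, and an isomorphism $S*T*U'\to V$ on the remaining factors. Then $\rho(\Lambda_0)=R*U'*V$, so $\Lambda$ is generated by $\Lambda_0$ and $\rho(\Lambda_0)$.

Second, choose an embedding
$$j\colon\Lambda\hookrightarrow Q\le S\le\Lambda.$$
One exists because $\Lambda$ is a free product of $2m+8\le|B|$ copies of $B$, while the normal closure of one factor of $B*B$ is a free product of $|B|$ copies of $B$.

Third, let $Z=\mathbb F_2^k\smallsetminus\{0\}$, and let $z_1,\dots,z_k$ be the standard basis of $\mathbb F_2^k$. Let $f_1,\dots,f_{m+6}\colon B\to\Lambda_0$ be the inclusions of the free factors. Identifying $T$ and $U$ with $B$, define $\theta\colon E\to\Lambda_0\wr_ZB$ by
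$$\theta(t)=t\in B\quad(t\in T),\qquad \theta(u)=\prod_{i=1}^{m+6}z_i*f_i(u)\quad(u\in U).$$
By Lemma 2.3, $\theta$ is surjective.

### The recursion

Take an $\mathbb F_2$-vector space whose basis is the disjoint union of
$$\Omega=\{z_0,z_1,\dots,z_k,\ z_0',z_1',\dots,z_k'\},$$
the set $Y$, and enough further vectors to make its dimension $n$ divisible by $k$. Let $X$ be its set of non-zero vectors and $A$ its general linear group.

Identify $Z$ with the set of non-zero vectors in the span of $z_1,\dots,z_k$. Let $Z'$ be the corresponding set for $z_1',\dots,z_k'$, and write $z\mapsto z'$ for the natural bijection.

Embed $B$ in $A$ by letting it act naturally on both spans and fix all other basis vectors. Embed $\operatorname{Sym}(Y)$ in $A$ by letting it permute $Y$ and fix all other basis vectors. Taking trivial coordinates outside $Y$ gives $S\wr\operatorname{Sym}(Y)\le\Lambda\wr_XA$.

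Define $\psi\colon\Lambda\to\Lambda\wr_XA$ on the free factors, in the following order.

1. On $R$, let $\psi$ be a surjection onto the top group $A$. One exists by Lemma 2.4.
2. On $S$, let $\psi=\varphi$.
3. For $e\in E$ with $\theta(e)=(\lambda_z)_{z\in Z}\,b$, let
$$\psi(e)=(z_0*e)\,(z_0'*e)\prod_{z\in Z}(z*\lambda_z)\,\bigl(z'*\rho(\lambda_z)\bigr)\cdot b. \tag{1}$$
This is a homomorphism because $\{z_0\}$, $\{z_0'\}$, $Z$ and $Z'$ are disjoint $B$-invariant sets.
4. On $U'$, let $\psi(\rho(u))=j_*\psi(u)$ for $u\in U$. Now $\psi$ is defined on $\Lambda_0$.
5. On $V$, let $\psi(\rho(g))=j_*\psi(g)$ for $g\in S*T*U'$.

Since $\rho$ is the identity on $R$ and $j_*$ is the identity on $A$, we have
$$\psi\rho=j_*\psi\quad\text{on all of }\Lambda_0. \tag{2}$$
Put $K=\Lambda_0\cap\ker\psi$.

**Lemma 3.2.** *We have $\psi(\Lambda_0)=\Lambda\wr_XA$ and $\ker\psi=\langle\!\langle K,\rho(K)\rangle\!\rangle$.*

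*Proof.* For $u\in U$, the element $\psi(u)$ lies in $\Lambda^X$ and is supported on the linearly independent set $\Omega$. Its coordinates define homomorphisms $U\to\Lambda$. These include all $f_i$ and all $\rho f_i$, so their images generate $\Lambda$. By Lemma 2.3, the subgroup $C=R*U$ already satisfies $\psi(C)=\Lambda\wr A$.

It follows that $\Lambda_0=CK$, and so $\rho(\Lambda_0)=\rho(C)\rho(K)$. Since $\rho(C)=R*U'$ lies in $\Lambda_0$, we obtain
$$\Lambda=\Lambda_0\,\langle\!\langle\rho(K)\rangle\!\rangle.$$
By (2), $\rho(K)\le\ker\psi$. Therefore $\ker\psi=K\,\langle\!\langle\rho(K)\rangle\!\rangle$. ∎

### The presentation

Let $N=\theta^{-1}(K^Z)$, a normal subgroup of $E$. Define
$$M=\langle\!\langle K,\rho(K),N,J\rangle\!\rangle\trianglelefteq\Lambda,\qquad G=\Lambda/M.$$

**Proposition 3.3.** *The group $G$ is finitely presented and perfect, and $\psi$ induces an isomorphism $G\to G\wr_XA$.*

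*Proof.* The groups
$$\Lambda_0/K\cong\Lambda\wr_XA\qquad\text{and}\qquad E/N\cong(\Lambda\wr_XA)\wr_ZB$$
are finitely presented and superperfect. By Lemma 2.1, $K$ and $N$ are normal closures of finite sets in $\Lambda_0$ and $E$ respectively, and
$$K=[K,\Lambda_0],\qquad N=[N,E]. \tag{3}$$
By (S1), $J$ is the normal closure of a finite set in $S$. Hence $M$ is the normal closure of a finite set in $\Lambda$, and $G$ is finitely presented. It is perfect because $\Lambda$ is.

Put $P=\psi(M)$. We claim that $P=M^X$. By Lemma 3.2, $P$ is the normal closure of $\psi(N)\cup\psi(J)$ in $\Lambda\wr A$.

If $e\in N$, then in (1) we have $b=1$, and all coordinates lie in $N\cup K\cup\rho(K)$. Also $\psi(J)\le J^Y$. Thus $P\le M^X$.

For the converse, let $M_0=\langle\!\langle K,\rho(K),N\rangle\!\rangle$. By (3), $M_0=[M_0,\Lambda]$. Since $\theta(N)=K^Z$, formula (1) shows that every element of $N\cup K\cup\rho(K)$ is a coordinate of an element of $\psi(N)$. Lemma 2.2 therefore gives
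$$M_0=[M_0,\Lambda]\le I(P).$$
By (S3), also $J\le I(P)$. So $M\le I(P)$, and $M^X\le P$. This proves the claim.

Finally, $\psi$ is surjective and $\ker\psi\le M$. Hence it induces an isomorphism $\Lambda/M\to(\Lambda\wr A)/M^X=G\wr A$. ∎

## 4. The action is faithful

We continue to write $\psi$ for the induced isomorphism $G\to G\wr A$. The action of $\Lambda$ on $X^*$ factors through $G$. Bars denote images in $G$.

For $d\ge0$, let $F_d$ be the subgroup of elements of $G$ all of whose sections at level $d$ lie in $\bar S$. Put $F_{-1}=1$. Since $\bar S$ is closed under sections, we have
$$F_{-1}\le F_0=\bar S\le F_1\le\cdots.$$
Let $F=\bigcup_dF_d$.

By (2), the image of $\rho(\Lambda_0)=R*U'*V$ lies in $F_1$. Thus every free factor of $\Lambda$ other than $T$ and $U$ has its image in $F$. In particular, $G=\langle F,\bar T,\bar U\rangle$.

**Lemma 4.1.** *The kernel of the action of $S$ on $X^*$ is $J$, and $\bar S\cong S/J$. The group $F$ acts faithfully.*

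*Proof.* The subtree $Y^*$ is $S$-invariant and carries the action defined by $\varphi$. So an element of $S$ acting trivially on $X^*$ lies in $J$. Conversely, $J\le M$, and $M$ acts trivially. Hence $S\cap M=J$, and $F_0=\bar S$ acts faithfully.

Let $d\ge1$, and suppose $g\in F_d$ acts trivially. Its first-level sections lie in $F_{d-1}$ and act trivially, so they are trivial by induction. Thus $\psi(g)=1$, and $g=1$. ∎

**Lemma 4.2.** *The group $\bar E$ acts faithfully.*

*Proof.* Suppose $e\in E$ acts trivially, and write $\theta(e)=(\lambda_z)\,b$. By (1), $b=1$ and each $\rho(\lambda_z)$ acts trivially.

Therefore $\psi\rho(\lambda_z)=j_*\psi(\lambda_z)$ has trivial top permutation, and its coordinates are elements of $Q$ that act trivially. These coordinates equal $1$, by Lemma 4.1 and (S2).

Since $j$ is injective, $\psi(\lambda_z)=1$ in $\Lambda\wr A$. So every $\lambda_z$ lies in $K$, which means that $e\in N\le M$. ∎

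**Proposition 4.3.** *The group $G$ acts faithfully on $X^*$.*

*Proof.* We use two facts about the recursion.

**(a)** If $e\in\bar T\cup\bar U$ and $x\in X$, then either $e@x\in F$, or else $x\in\Omega$, $x^e=x$ and $e@x\in\bar T\cup\bar U$.

Indeed, $t\in T$ has section $t$ at the fixed letters $z_0,z_0'$ and trivial sections elsewhere. An element of $U$ fixes every letter and has trivial sections outside $\Omega$. Each of its sections lies in one of $R,S,T,U,U',V$.

**(b)** Every element of $\bar S$ fixes each letter of $\Omega$ and has trivial section there.

Suppose some $g\ne1$ in $G$ acts trivially. Write
$$g=h_0e_1h_1\cdots e_\ell h_\ell,\qquad e_i\in\bar T\cup\bar U,\quad h_i\in F_d,\quad d\ge-1.$$
Choose $g$ and this expression so that $\ell$ is minimal and, subject to that, $d$ is minimal. Lemma 4.1 gives $\ell\ge1$, and Lemma 4.2 gives $d\ge0$.

Since $\psi$ is injective on $G$, some section $g@x$ is non-trivial. It too acts trivially. We have
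$$g@x=h_0'e_1'h_1'\cdots e_\ell'h_\ell',$$
where each primed factor is a section of the corresponding factor of $g$. That section is taken at the image of $x$ under the preceding factors.

If some $e_i'$ lies in $F$, then (a) gives an expression for $g@x$ with fewer than $\ell$ factors from $\bar T\cup\bar U$. This contradicts minimality. Hence each $e_i'$ lies in $\bar T\cup\bar U$ and is the section of $e_i$ at a letter of $\Omega$ fixed by $e_i$.

If $d\ge1$, then all $h_i'$ lie in $F_{d-1}$. This contradicts the minimality of $d$.

If $d=0$, write $h_i'=h_i@y$. Since $\ell\ge1$, the factor $h_i$ is adjacent to one of $e_1,\dots,e_\ell$. So $y$ or $y^{h_i}$ lies in $\Omega$. By (b), $y\in\Omega$ and $h_i'=1$. Thus all $h_i'$ lie in $F_{-1}$, which again contradicts the minimality of $d$. ∎

Finally, suppose the recursion on $S/J$ is finite-state. Then every element of $F$ has finitely many iterated sections. By (a), each iterated section of an element of the finite set $\bar T\cup\bar U$ either lies in that set or is an iterated section of one of finitely many elements of $F$. So the recursion on $G$ is finite-state. This completes the proof of Theorem 3.1.

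## 5. Construction of seeds

**Proposition 5.1.** *Let $H$ be a finitely presented self-similar group with $s$ generators. For every sufficiently large even $k$, there is a seed of rank $2s+12$ such that $H$ embeds in $S/J$. If $H=1$, the recursion on $S/J$ can be taken to be finite-state.*

The rank is independent of $k$, which will allow us to apply Theorem 3.1.

*Proof.* Write $H^{\mathrm{ab}}$ as the direct sum of $\mathbb Z^\nu$ and a finite group of exponent $c\ge1$. Take any even $k\ge6$ with $2^k>c+\nu$. As before, $B=\mathrm{GL}_k(\mathbb F_2)$ and $Z=\mathbb F_2^k\smallsetminus\{0\}$.

**Step 1: adjoining $B*B$.** The group $B*B$ has a finitely generated free subgroup of finite index, and this subgroup embeds in $\mathrm{SL}_2(\mathbb Z)$. Inducing the representation embeds $B*B$ in some $\mathrm{GL}_q(\mathbb Z)$ with $q\ge3$. Since $B*B$ is perfect, the image lies in $\mathrm{SL}_q(\mathbb Z)$.

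The affine group $\Gamma=\mathbb Z^q\rtimes\mathrm{SL}_q(\mathbb Z)$ is finitely presented and perfect. It is generated by three elements: a basis translation, an elementary matrix, and a signed cyclic permutation matrix.

Its action on $2$-adic vectors gives a faithful recursion with alphabet $\{0,1\}^q$, as in [BS]. Explicitly, the map $v\mapsto vg+w$ sends the letter $y$ to the letter $y'\equiv yg+w\pmod 2$, with section
$$v\mapsto vg+\tfrac12(yg+w-y').$$
The translation parts of the iterated sections stay bounded, so this recursion is finite-state.

Put $L=H\times\Gamma$. This group is finitely presented, contains $H$ and $B*B$, and satisfies $L^{\mathrm{ab}}=H^{\mathrm{ab}}$. It has generators $l_1,\dots,l_{s+3}$. Letting each direct factor act on its own alphabet gives a faithful recursion on $L$ over the disjoint union $Y_1$ of the two alphabets. It is finite-state if $H=1$.

**Step 2: generation by copies of $B$.** Let $D$ be the kernel of the homomorphism $L\wr_ZB\to L^{\mathrm{ab}}$ that adds the images of the coordinates.

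We use [BHMS, Theorem A]: a subgroup of a finite direct product of finitely presented groups is finitely presented if its projection to every pair of factors has finite index. The finite-index subgroup $D\cap L^Z$ of $D$ surjects onto every pair of factors. Hence $D$ is finitely presented. (For $H=1$ we have $D=L\wr_ZB$, and this theorem is not needed.)

We claim that $D$ is generated by $B$ and its $s+3$ conjugates $B^{z_1*l_i}$. The subgroup $D_0\le D$ that they generate contains each $[z_1*l_i,b]$ with $b\in B$. Since $B$ is $2$-transitive on $Z$, the group $D_0$ contains all elements
$$(z*l_i)(w*l_i^{-1}),\qquad z\ne w\in Z. \tag{4}$$
Commutators of two such elements, chosen to overlap only at $z$, give all $z*[l_i,l_{i'}]$. Conjugating by elements (4) then gives $[L,L]^Z\le D_0$. Modulo $[L,L]^Z$, the elements (4) generate the sum-zero subgroup of $(L^{\mathrm{ab}})^Z$. Thus $D_0=D$.

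Next we embed $L$ in $D$. Let $g_1,\dots,g_\nu\in L$ represent a basis of the summand $\mathbb Z^\nu$ of $L^{\mathrm{ab}}$, and let $\chi_i\colon L\to\mathbb Z$ be the coordinate homomorphisms. List $Z$ starting with $z_1$, and put
$$\iota(l)=\bigl(\underbrace{l,\dots,l}_{c},\ g_1^{-c\chi_1(l)},\dots,g_\nu^{-c\chi_\nu(l)},\ 1,\dots,1\bigr).$$
This defines an embedding $\iota\colon L\to D$ whose $z_1$-coordinate is the identity map.

Apply the recursion of $L$ in each coordinate, and then apply $\iota_*$. This gives an injective homomorphism
$$D\le L\wr_ZB\longrightarrow L\wr\operatorname{Sym}(Z\times Y_1)\longrightarrow D\wr\operatorname{Sym}(Z\times Y_1).$$
Under this recursion, $\iota(l)$ acts on the subtree $(\{z_1\}\times Y_1)^*$ as $l$ acts on $Y_1^*$. So $\iota(L)$ acts faithfully. The recursion is injective and all its sections lie in $\iota(L)$, so $D$ acts faithfully too.

If $H=1$, then $\iota(l)=z_1*l$. Its sections are trivial or of the form $\iota(l@y)$, so the recursion on $D$ is finite-state.

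**Step 3: lifting to a free product.** Let $S_1$ be a free product of $s+6$ copies of $B$. Define a surjection $\pi\colon S_1\to D$ as follows. Send $s+4$ of the factors isomorphically onto the generating subgroups from Step 2. Send the free product $Q$ of the other two isomorphically onto $\iota(B*B)$. Put $J_1=\ker\pi$.

The group $D$ acts faithfully on a locally finite rooted tree, so it is residually finite. Choose a finite quotient $D^\circ$ into which all $s+6$ factors inject. Replace the alphabet of $D$ by
$$Y_0=(Z\times Y_1)\times D^\circ,$$
where $D$ acts on the last coordinate by right multiplication and sections ignore that coordinate. The recursion remains faithful, and it remains finite-state if it was so. Each free factor of $S_1$ now acts freely on $Y_0$.

We can therefore lift the recursion to $\varphi_0\colon S_1\to S_1\wr\operatorname{Sym}(Y_0)$. For each free factor and each of its orbits, choose a base point $y$. For each $b$ in that factor, choose a lift $\gamma(b)\in S_1$ of $\pi(b)@y$. Define the coordinate of $\varphi_0(b')$ at $y^b$ to be
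$$\gamma(b)^{-1}\gamma(bb').$$
This is well defined because the action is free. It defines a homomorphism on the factor, and its image under $\pi$ is $\pi(b')@y^b$. Thus $\varphi_0$ lifts the recursion of $D$, and $\varphi_0(J_1)\le J_1^{Y_0}$.

**Step 4: doubling.** Let $S=S_1*S_2$, where $S_2$ is a second copy of $S_1$. Let $\tau$ be the involution exchanging the two copies, and let $\eta\colon S\to S_1$ be the retraction killing $S_2$. Put $Y=Y_0\sqcup\{o\}$, and define a recursion by
$$\varphi(g)=\varphi_0(\eta(g))\cdot\bigl(o*\tau(g)\bigr).$$

Let $J$ be the kernel of the surjection $(\pi\eta,\pi\eta\tau)\colon S\to D\times D$. Then $\tau(J)=J$ and $\eta(J)\le J_1\le J$. Hence $\varphi(J)\le J^Y$, and $J$ acts trivially.

Conversely, $g\in S$ acts on $Y_0^*$ as $\pi\eta(g)$ and on $oY_0^*$ as $\pi\eta\tau(g)$. So $J$ is exactly the kernel of the action. This proves (S1) and (S2), and shows that $H$ embeds in $S/J\cong D\times D$.

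For (S3), let $P\le J^Y$ be the normal closure of $\varphi(J)$ in $S\wr\operatorname{Sym}(Y)$. If $g\in J_1$, then $\varphi(\tau(g))=o*g$. So $J_1\le I(P)$.

For arbitrary $g\in J$, it follows that $\varphi_0(\eta(g))\in J_1^{Y_0}\le P$. Hence $o*\tau(g)\in P$. Thus $J=\tau(J)\le I(P)$, and $P=J^Y$.

Finally, the sections of $(g,h)\in D\times D$ are $(h,g)$ and the elements $(g@y,1)$. So the recursion on $S/J$ is finite-state when $H=1$. ∎

## 6. Proofs of Theorems A and B

**Proof of Theorem A.** Choose an even $k\ge2s+18$ large enough for Proposition 5.1, and apply Theorem 3.1. We obtain a finitely presented perfect group $G\le\operatorname{Aut}(X^*)$ containing $H$, with $G=G\wr_XA$. For $H=1$, it is generated by a finite set closed under sections, that is, by a finite automaton.

Iterating the equality $G=G\wr A$ shows that $G$ is level-transitive and that
$$\operatorname{Stab}_G(d)=\operatorname{Rist}_G(d)=G^{X^d}$$
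for all $d$. Thus $G$ is infinite and is regular branch over itself.

The remaining assertion follows from the standard double commutator argument [G2]. Suppose a normal subgroup contains an element $g$ that moves a vertex $v\in X^d$. For all $h,h'\in G$, it then contains
$$[[v*h,\,g],\,v*h']=v*[h^{-1},h'].$$
Since $G$ is perfect, it contains $v*G$. By level-transitivity, it contains $\operatorname{Stab}_G(d)$. So $G$ is just-infinite, and its profinite, branch and congruence topologies coincide. ∎

**Proof of Theorem B.** The *mother group* $\mathfrak M_l$ acts on the tree over $\{0,\dots,l\}$. It is generated by the rooted permutations $\alpha\in\operatorname{Sym}\{0,\dots,l\}$ and the elements
$$\mu=(\mu,\alpha_1,\dots,\alpha_l)\,\beta,$$
where the $\alpha_i$ are rooted permutations and $\beta\in\operatorname{Sym}\{1,\dots,l\}$. By [BKN, Theorem 3.3], every finitely generated group of bounded finite-state automorphisms embeds in $\mathfrak M_l\wr\operatorname{Sym}(l+1)$ for some $l$.

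Construct $G$ as above with $k\ge l$. For a permutation $\alpha$ of $\{0,\dots,l\}$, let $\hat\alpha\in A$ permute both $z_0,\dots,z_l$ and $z_0',\dots,z_l'$ according to $\alpha$, fixing all other basis vectors. Choose $r_\alpha\in R$ with $\psi(r_\alpha)=\hat\alpha$. For each generator $\mu$, choose $e_\mu\in E$ with
$$\theta(e_\mu)=\prod_{i=1}^l(z_i*r_{\alpha_i})\cdot\beta,$$
where $\beta$ is regarded as a permutation matrix in $B$.

Since $\rho$ is the identity on $R$, formula (1) shows that $e_\mu$ has top permutation $\hat\beta$. Its sections are $e_\mu$ at $z_0,z_0'$, are $r_{\alpha_i}$ at $z_i,z_i'$ for $1\le i\le l$, and are trivial elsewhere.

For a word $w$ in the generators of $\mathfrak M_l$, let $\tilde w\in G$ be the corresponding product of the $r_\alpha$ and $e_\mu$. Suppose $w$ has top permutation $\sigma$ and section words $w_0,\dots,w_l$. Then $\tilde w$ has top permutation $\hat\sigma$, section $\tilde w_i$ at $z_i$ and $z_i'$, and trivial sections elsewhere.

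By induction on $d$, the word $w$ acts trivially on level $d$ if and only if $\tilde w$ does. Since $G$ acts faithfully, $\mathfrak M_l$ embeds in $G$. Using the coordinates $z_0,\dots,z_l$, we conclude that $\mathfrak M_l\wr\operatorname{Sym}(l+1)$ embeds in $G\wr A=G$. ∎

## 7. Proof of Theorem C

For rings, the argument of Section 3 is simpler because no central errors arise. This section has its own notation. Rings are associative and unital, and operators act on the left.

### A finitely presented ring with $R\cong R\times R$

Let $F$ be the free ring on five generators
$$(g_1,\dots,g_5)=(s_0,s_1,t_0,t_1,x).$$
Let $p\colon F\to\Lambda$ be the quotient by the Leavitt relations
$$t_0s_0=t_1s_1=1,\qquad t_0s_1=t_1s_0=0,\qquad s_0t_0+s_1t_1=1.$$
In $\Lambda$, put $a_i=s_0^is_1$ and $b_i=t_1t_0^i$. Then $b_ia_i=1$, and $b_ia_l=0$ for $i\ne l$.

Define ring homomorphisms $\delta,\Delta\colon F\to\Lambda$ by
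$$\delta(g_i)=b_ixa_i\quad(1\le i\le5),\qquad \Delta(f)=s_0\,\delta(f)\,t_0+s_1\,p(f)\,t_1.$$
In $\Lambda\times\Lambda$, put
$$y_i=(\Delta(g_i),\Delta(g_i))\quad(1\le i\le5),\qquad y_6=(x,x),\qquad y_7=(1,0).$$
Define $\psi\colon\Lambda\to\Lambda\times\Lambda$ by
$$\psi(s_i)=(s_i,s_i),\qquad \psi(t_i)=(t_i,t_i),\qquad \psi(x)=\sum_{i=1}^7(a_i,a_i)\,y_i\,(b_i,b_i).$$
Then $\psi(b_ixa_i)=y_i$ for $1\le i\le7$. Consequently $\psi\delta=(\Delta,\Delta)$. The image of $\psi$ contains the diagonal and $(1,0)$, so $\psi$ is surjective.

The ring $\Lambda\times\Lambda$ is finitely presented, since it is obtained from $\Lambda$ by adjoining a central idempotent. Hence $N=\ker(\psi p)$ is a finitely generated ideal of $F$. Let $M$ be the ideal of $\Lambda$ generated by $p(N)=\ker\psi$ and $\delta(N)$. Then $R=\Lambda/M$ is finitely presented.

We have $t_0\Delta(f)s_0=\delta(f)$ and $t_1\Delta(f)s_1=p(f)$. So $M$ is also the ideal generated by $\Delta(N)$. The ideal $\psi(M)$ is generated by the elements $(\Delta(f),\Delta(f))$ with $f\in N$, and therefore equals $M\times M$. Since $\ker\psi\subseteq M$, we obtain $R\cong R\times R$.

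### The ring $R$ is non-zero

Let $W$ be the free abelian group on the infinite binary sequences with finitely many zeros. Let $s_i$ prepend the digit $i$. Let $t_i$ delete an initial $i$ and send all other sequences to zero. These operators satisfy the Leavitt relations.

Each basis sequence is uniquely of the form $0^i1\xi$ with $i\ge0$. For $w\in\operatorname{End}(W)$, define
$$w^\infty(0^i1\xi)=a_i\,w(\xi).$$
The map $w\mapsto w^\infty$ is a ring homomorphism, and $w^\infty=s_0w^\infty t_0+s_1wt_1$.

Define the operator $x$ by $x(0^i1\xi)=a_i\,w_i(\xi)$, where
$$w_i=g_i^\infty\quad(1\le i\le5),\qquad w_6=x,\qquad w_7=1,\qquad w_i=0\ \text{ otherwise}.$$
This is a definition by induction on the number of zeros, since the right side evaluates $x$ only on sequences with fewer zeros than $0^i1\xi$.

We obtain a representation $\pi\colon\Lambda\to\operatorname{End}(W)$ with $\pi(b_ixa_i)=w_i$. It follows that $\pi\delta(f)=(\pi p(f))^\infty$ for all $f\in F$, and hence that $\pi\Delta=\pi\delta$.

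Let $\psi_1$ be the first component of $\psi$. Then
$$\pi\psi_1(x)=\sum_{i=1}^7a_iw_ib_i=\pi(x),$$
so $\pi\psi_1=\pi$. Thus $\pi p(N)=\pi\psi_1p(N)=0$, and therefore $\pi\delta(N)=0$ as well. Hence $\pi(M)=0$, and $R\ne0$.

### The group

We pass from rings to groups through Steinberg groups, as is also done in [OA]. The group $\mathrm{St}_5(R)$ has generators $x_{ij}(r)$, for $r\in R$ and distinct $i,j\in\{1,\dots,5\}$. Its relations are
$$x_{ij}(r)x_{ij}(r')=x_{ij}(r+r'),$$
$$[x_{ij}(r),x_{jl}(r')]=x_{il}(rr')\quad(i\ne l),\qquad [x_{ij}(r),x_{kl}(r')]=1\quad(j\ne k,\ i\ne l).$$

Krstić and McCool [KM, Theorem 3] proved that $\mathrm{St}_n$ of a finitely presented ring is finitely presented for $n\ge4$. So $\mathrm{St}_5(R)$ is finitely presented. It is non-trivial because it maps onto the group generated by the elementary matrices over $R$.

In $\mathrm{St}_5(R\times R)$, the relations show that $x_{ij}(r,0)$ commutes with $x_{kl}(0,r')$ whenever $(k,l)\ne(j,i)$. It therefore also commutes with
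$$x_{ji}(0,r')=[x_{jl}(0,r'),x_{li}(0,1)],\qquad l\ne i,j.$$
Hence the two natural homomorphisms $\mathrm{St}_5(R)\to\mathrm{St}_5(R\times R)$ have commuting images. Together they give an inverse to the natural map $\mathrm{St}_5(R\times R)\to\mathrm{St}_5(R)\times\mathrm{St}_5(R)$. Therefore
$$\mathrm{St}_5(R)\cong\mathrm{St}_5(R\times R)\cong\mathrm{St}_5(R)\times\mathrm{St}_5(R).\qquad∎$$

## References

[Ba] L. Bartholdi, *Endomorphic presentations of branch groups*, J. Algebra 268 (2003), 419–443; arXiv:math/0007062.

[BGS] L. Bartholdi, R. Grigorchuk, Z. Šunić, *Branch groups*, Handbook of Algebra, Vol. 3, North-Holland, 2003, 989–1112.

[BKN] L. Bartholdi, V. Kaimanovich, V. Nekrashevych, *On amenability of automata groups*, Duke Math. J. 154 (2010), 575–598.

[BSZ] L. Bartholdi, O. Siegenthaler, P. Zalesskii, *The congruence subgroup problem for branch groups*, Israel J. Math. 187 (2012), 419–450.

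[BM] G. Baumslag, C. F. Miller III, *Some odd finitely presented groups*, Bull. London Math. Soc. 20 (1988), 239–244.

[BMS] G. Baumslag, A. Myasnikov, V. Shpilrain, *Open problems in combinatorial group theory*, online list, section "Finitely presented groups".

[BHMS] M. Bridson, J. Howie, C. F. Miller III, H. Short, *On the finite presentation of subdirect products and the nature of residually free groups*, Amer. J. Math. 135 (2013), 891–933.

[BS] A. Brunner, S. Sidki, *The generation of $GL(n,\mathbb Z)$ by finite state automata*, Internat. J. Algebra Comput. 8 (1998), 127–139.

[Ga] A. Garrido, *On the congruence subgroup problem for branch groups*, Israel J. Math. 216 (2016), 1–13.

[GS] A. Garrido, Z. Šunić, *Branch groups with infinite rigid kernel*, arXiv:2310.06581.

[G1] R. Grigorchuk, *An example of a finitely presented amenable group not belonging to the class EG*, Sb. Math. 189 (1998), 75–95.

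[G2] R. Grigorchuk, *Just infinite branch groups*, in: New Horizons in pro-$p$ Groups, Birkhäuser, 2000, 121–179.

[KM] S. Krstić, J. McCool, *Presenting $GL_n(k\langle T\rangle)$*, J. Pure Appl. Algebra 141 (1999), 175–183.

[Ly] I. Lysenok, *A system of defining relations for a Grigorchuk group*, Math. Notes 38 (1985), 784–792.

[Ne] P. M. Neumann, *Some questions of Edjvet and Pride about infinite groups*, Illinois J. Math. 30 (1986), 301–316.

[OA] OpenAI, *An infinite finitely presented periodic group*, preprint, 2026, github.com/openai/math.

[SW] M. Sapir, D. Wise, *Ascending HNN extensions of residually finite groups can be non-Hopfian and can have very few finite quotients*, J. Pure Appl. Algebra 166 (2002), 191–202.

[St] R. Steinberg, *Generators, relations and coverings of algebraic groups, II*, J. Algebra 71 (1981), 527–543.

[TJ] J. M. Tyrer Jones, *Direct products and the Hopf property*, J. Austral. Math. Soc. 17 (1974), 174–196.

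[Za] M. Zaremsky, *Embedding finitely presented self-similar groups into finitely presented simple groups*, arXiv:2405.09722.
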